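# The AGT correspondence for orthosymplectic quivers

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove the AGT correspondence for linear and cyclic quivers of any length whose gauge groups are alternately $\mathrm{SO}(2N)$ and $\mathrm{Sp}(2N-2)$, joined by half-hypermultiplets. We define the instanton partition function by a localised square root Euler class on orthosymplectic ADHM data, and we construct the vertex operator of the minimal twist field for the $W$-algebra of type $D_N$. The partition function equals the conformal block of these operators on the sphere or torus, up to a factor independent of all Coulomb parameters and masses.

**Contents.** 0. Introduction. 1. Quivers and Kac hyperplanes. 2. Orthosymplectic instantons with half-hypermultiplets. 3. Poles of the partition function. 4. Twisted vertex operators. 5. Conformal blocks. 6. Example: the first residues.

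## 0. Introduction

*Bifundamental matter* in type $A$ is the Euler class of the Ext bundle on a product of two instanton moduli spaces. It acts as a vertex operator [CO, Ne], and this gives the AGT correspondence [AGT] for chains of unitary groups. In classical types the chain becomes

$$\cdots\ -\ \mathrm{SO}(2N)\ -\ \mathrm{Sp}(2N-2)\ -\ \mathrm{SO}(2N)\ -\ \mathrm{Sp}(2N-2)\ -\ \cdots$$

and each edge carries a *half-hypermultiplet*. The Ext bundle is now orthogonal, and one needs a square root of its Euler class. In general there is no symplectic resolution of the moduli spaces on which to take this root.

In this paper we construct the square root, and prove that such chains compute conformal blocks of twist fields.

### 0.1. Orthosymplectic quivers and twist fields

**0.1.1.** Consider a linear or cyclic chain as above, with $N\ge2$ and $L$ gauge groups. Let $Z$ be its instanton partition function (2.4.3), and $\mathcal B$ the $W(D_N)$ conformal block with one twist field for each edge (5.1.1). Both are series in $q_1^{1/2},\dots,q_L^{1/2}$. Their coefficients are rational in $\varepsilon_1,\varepsilon_2$, the Coulomb parameters and the masses.

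**Theorem A** (Theorem 6.2.1). *We have $Z=C\cdot\mathcal B$, where the coefficients of the series $C$ depend only on $\varepsilon_1,\varepsilon_2$.*

Tachikawa [Ta] attached the linear chains to punctured curves on which the Pfaffian has square root singularities. Hollands, Keller and Song [HKS1, HKS2] formulated the correspondence and tested it in low orders for $N=2$. For gauge theory without matter, AGT is a theorem in simply-laced types [SV, MO, BFN]. We know of no published proof for any quiver in which a half-hypermultiplet joins two gauge groups.

**0.1.2. Construction sketch.** To the ADHM data at the nodes we add one field for each edge. The equations then form an isotropic section of an orthogonal bundle, which has a localised square root Euler class as in [EG, OT]. Compare [AKL] for unitary gauge origami.

Orthosymplectic ADHM data have no useful stability parameter, so we perturb the quotient by a flag variety, as in [JKKW]. Conformality of the quiver makes the answer independent of the perturbation.

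**Theorem B** (Propositions 2.4.2, 3.2.1). *The series $Z$ is well defined. Its poles in the Coulomb parameters are simple and lie on Kac hyperplanes. Each residue is a multiple of $Z$ at shifted parameters.*

On the other side, $W(D_N)$ is generated by a Pfaffian current [LF].

**Theorem C** (Theorem 4.3.3). *Between generic untwisted and twisted Fock modules there is a unique normalised operator at which the Pfaffian current has at most an inverse square root singularity.*

### 0.2. Axiomatics

**0.2.1.** We compare the two sides through four properties: Weyl symmetry, a residue recursion, boundedness in one direction, and reduction of the rank by Higgsing. We call a family of series with these properties a *recursive system*.

**Theorem D** (Theorem 1.2.2). *A recursive system is determined by its residues on the first Kac hyperplanes, up to factors independent of the Coulomb parameters and masses.*

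Residue recursions go back to Zamolodchikov [Za], and were applied to AGT in [Po, FL, HJS]. Sending parameters at all nodes to infinity together follows [CCY]. The further idea here is to treat all ranks at once. Higgsing can be done and undone in two ways, and comparing them moves poles. As a result we never compute a fusion polynomial or the norm of a singular vector above level one.

### 0.3. Relation to cohomological Hall modules

**0.3.1.** DeHority and Latyntsev [DL] approach AGT in classical types through the stacks of orthosymplectic ADHM data. They expect a Kirwan map from the homology of these stacks to the intersection cohomology of Uhlenbeck spaces.

Theorem A gives a numerical form of this. Cut a linear quiver at a gauge node $j$. The coefficient of $q_j^k$ in $Z/C$ is then a pairing between the two halves through the level $k$ part of a Fock module. By [BFG], this space has the dimension of that intersection cohomology.

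**0.3.2. Remark.** We do not construct the Kirwan map, and we do not determine $C$. Our $Z$ is a geometric definition of the contour integrals of [NS, HKS1], see 2.4.4. We do not compare it to all orders with the contour prescriptions used in physics.

## 1. Quivers and Kac hyperplanes

In this section we state the properties shared by partition functions and conformal blocks, and show that they leave almost no freedom.

### 1.1. Notation

**1.1.1.** Put
$$\hbar=\varepsilon_1+\varepsilon_2,\qquad \varepsilon_\pm=\tfrac12(\varepsilon_1\pm\varepsilon_2),\qquad \kappa=-\varepsilon_1\varepsilon_2,\qquad \mathbf K=\mathbf Q(\varepsilon_1,\varepsilon_2).$$

A *linear quiver* has nodes $0,\dots,L+1$, of which $1,\dots,L$ are *gauge nodes*. A *cyclic quiver* has nodes $\mathbf Z/L$ with $L\ge2$ even, and all are gauge nodes. In both cases the edges are $j\to j+1$, and the nodes are alternately *orthogonal* and *symplectic*.

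Fix a *rank* $N\ge2$. An orthogonal node $j$ carries a parameter $a^{(j)}$ with $N$ coordinates, and the root system $D_N$. A symplectic node carries a parameter with $N-1$ coordinates, and the root system $C_{N-1}$. The parameters at the two ends of a linear quiver are the *masses*. Each gauge node has a formal variable $q_j^{1/2}$.

**1.1.2.** Let $a$ be the parameter of a gauge node, $\alpha$ a root, and $r,s\ge1$ integers. The *Kac hyperplane* $H=H(\alpha,r,s)$ is the zero locus of
$$h=\alpha(a)+r\varepsilon_1+s\varepsilon_2 .$$
Its *level* is $\ell(H)=rs$ if $\alpha=\pm e_i\pm e_k$, and $\ell(H)=rs/2$ if $\alpha=\pm2e_i$. We write $\operatorname{Res}_HY=(hY)|_H$.

For $a\in H$ put $a'=a+s\varepsilon_2\alpha^\vee$. Then $\alpha(a')=-r\varepsilon_1+s\varepsilon_2$, so for generic $a\in H$ the point $a'$ lies on no Kac hyperplane.

### 1.2. Recursive systems

**Definition 1.2.1.** A *recursive system* assigns to each quiver and each rank a series $Y=1+\cdots$ in the $q_j^{1/2}$, with coefficients rational over $\mathbf K$ in the parameters, such that the following hold.

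- **(S)** $Y$ is symmetric in the coordinates at each node. Changing the sign of one coordinate at a symplectic node fixes $Y$. At an orthogonal node $j$, it substitutes $q_k^{1/2}\mapsto-q_k^{1/2}$ once for each edge between $j$ and a gauge node $k$.
- **(P)** The poles of $Y$ are simple and lie on Kac hyperplanes. For $H$ at the node $j$,
$$\operatorname{Res}_HY=c_H\,q_j^{\ell(H)}\,Y\big|_{a^{(j)}\mapsto a^{(j)\prime}} .$$
Here $c_H$ is a function of $a^{(j-1)},a^{(j)},a^{(j+1)}$, and is the same for all quivers of rank $N$ and all gauge nodes of the given type.
- **(B)** If $\tau$ is added to the first coordinate at every node, each coefficient of $Y$ stays bounded as $\tau\to\infty$.
- **(H)** For one gauge node, write $Y_N(a;b;b')$ with $a=a^{(1)}$, $b=a^{(2)}$, $b'=a^{(0)}$. There is a series $v\in\mathbf K[[q]]$ such that, for all $N$,
$$Y_{N+1}(\tau,a;\ \tau+\varepsilon_+,b;\ \tau-\varepsilon_+,b')=v\,Y_N(a;b;b').$$

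**Theorem 1.2.2.** *Let $Y,Y'$ be recursive systems with the same $c_H$ whenever $r=s=1$. Then, for every quiver and rank, $Y/Y'$ has coefficients in $\mathbf K$.*

*Proof.* We first note that a polynomial coefficient obeying (S) and (B) is constant. By (B) it is invariant under translation by the vector which is $e_1$ at every node. The images of this vector under the symmetries in (S) span the parameter space.

*One gauge node.* Fix its type. After dividing each system by its own $v^N$, we may assume $v=1$.

Suppose that $Y_N$ and $CY'_N$ agree below order $q^\ell$ for all $N$, where $C\in\mathbf K[[q^{1/2}]]$ obeys (S). Let $D_N$ be the coefficient of $q^\ell$ in their difference. Since $c_H$ is the residue of the coefficient of $q^{\ell(H)}$, the constants $c_H$ agree for $\ell(H)<\ell$. Thus $D_N$ is polynomial in $b,b'$, and its poles lie on hyperplanes of level exactly $\ell$ with $(r,s)\ne(1,1)$.

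Let $H$ be such a hyperplane, and put $R_N=\operatorname{Res}_HD_N$. We show that $R_N=0$. By (S) we may take $\alpha=e_1-e_2$ or $\alpha=2e_1$, and we put $k=1$ or $k=2$ respectively.

By (H) and (S), the value of $D$ is unchanged when we adjoin to $(a;b;b')$ a triple
$$(\tau;\ \tau\pm\varepsilon_+;\ \tau\mp\varepsilon_+).$$
Start from a generic point with $b_1=a_1-\varepsilon_+$. Adjoin $(a_1+\hbar;\,a_1+3\varepsilon_+;\,a_1+\varepsilon_+)$, and then remove $(a_1;\,a_1-\varepsilon_+;\,a_1+\varepsilon_+)$. The only Kac hyperplane through the intermediate point has $r=s=1$, so $D_{N+1}$ is regular there. Hence
$$D_N(a_1,a_2,\dots;\ a_1-\varepsilon_+,b_2,\dots;\ b')=D_N(a_1+\hbar,a_2,\dots;\ a_1+3\varepsilon_+,b_2,\dots;\ b').$$
The right side can have a pole on $H$ only if $(r-k)(s-k)=rs$. This means $r+s=k$, and so $r=s=1$, which is excluded. Therefore, for every $N$,
$$R_N=0\quad\text{when some } b_i=a_1-\varepsilon_+. \tag{1}$$

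Now start from a generic point of $H$, and adjoin $(\tau;\tau+\varepsilon_+;\tau-\varepsilon_+)$ with $\tau=a_1-\hbar$. Apart from $H$, the Kac hyperplanes through the new point have labels $(1,1)$, $(r+1,s+1)$ or $(r+2,s+2)$. The last two have level greater than $\ell$. So $R_{N+1}$ is regular at the new point, and equals $R_N$ there. It vanishes there by (1), since $\tau+\varepsilon_+=a_1-\varepsilon_+$.

Thus $D_N$ is a polynomial, and hence a constant. By (H) the constant does not depend on $N$, so we absorb it into $C$ and continue. It follows that all the $c_H$ of the two systems agree.

*General quivers.* Suppose $Y$ and $CY'$ agree below some total degree. By (P), each coefficient of their difference in that degree has no poles. It is therefore constant, and we absorb it into $C$. ∎

## 2. Orthosymplectic instantons with half-hypermultiplets

In this section we define the partition function.

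### 2.1. Localised square root Euler classes

**2.1.1.** Let a torus $T$ act on a smooth Deligne–Mumford stack $M$ of finite type. Let $E$ be an equivariant orthogonal bundle of even rank, oriented by a maximal isotropic subbundle $\Lambda$. Let $\sigma$ be an invariant isotropic section.

Choose a positive definite real form $E_{\mathbf R}$, invariant under the compact torus. By isotropy, $\operatorname{Re}\sigma$ vanishes only where $\sigma$ does. So the Euler class of $E_{\mathbf R}$ localises to a class
$$e(E,\sigma)\in H^\bullet_T\big(M,\ M\smallsetminus\sigma^{-1}(0)\big),$$
whose image in $H_T^\bullet(M)$ is $e(\Lambda)$. This is the topological form of the class of [EG, OT].

If the $T$-fixed zeros of $\sigma$ are compact, we integrate multiples of this class by the localisation formula. We use two standard properties of these integrals.

- (a) Suppose the $A$-fixed zeros are compact, for a subtorus $A$. Then the integral can be computed on $M^A$. It is regular at the generic point of $\operatorname{Lie}A$, and restricts there to the $A$-equivariant integral.
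- (b) The integral is invariant under homotopies of the real section whose fixed zeros stay in a compact set.

**Lemma 2.1.2.** *Let $E=E'\oplus K\oplus K^*$, oriented by $E'$ and $K$, and let $\sigma=(\sigma',\sigma^+,\sigma^-)$. Suppose $\sigma^+$ vanishes transversally along $M'$, and the fixed zeros of $\sigma'|_{M'}$ are compact. Then integrals against $e(E,\sigma)$ on $M$ equal those against $e(E',\sigma')$ on $M'$.*

*Proof.* Consider the real sections $(\operatorname{Re}\sigma',\ \sigma^++\theta\,\overline{\sigma^-})$ for $0\le\theta\le1$. For $\theta>0$ their zeros are those of $\sigma$, because $(\sigma',\theta^{-1/2}\sigma^+,\theta^{1/2}\sigma^-)$ is isotropic. At $\theta=0$ we get the Thom class of $M'$ times $e(E',\sigma')$. ∎

### 2.2. ADHM data

**2.2.1.** Let $T$ be the torus with basic weights $\varepsilon_+,\varepsilon_-$ and the $a_i^{(j)}$. Let $t$ be its character of weight $\varepsilon_+$. Let $\mathbf C^2$ be the symplectic plane with weights $\pm\varepsilon_-$, and $\mathbf C_{\varepsilon_-}$ its line of weight $\varepsilon_-$.

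At each node, let $W_j=W_j^+\oplus(W_j^+)^*$ carry a form of the type of the node, where $W_j^+$ has weights $a_i^{(j)}$. Let $V_j$ be a space of dimension $d_j$ with a form of the opposite type. We take $V_j=0$ unless $j$ is a gauge node.

Let $G$ be the product of the full isometry groups of the $V_j$, with Lie algebra $\mathfrak g=\bigoplus\mathfrak g_j$. Let $\mathfrak p_j$ be the space of self-adjoint endomorphisms of $V_j$. Put
$$X=\bigoplus_j t\otimes\big(\mathbf C^2\otimes\mathfrak p_j\ \oplus\ V_j\otimes W_j\big)\ \oplus\ \bigoplus_{j\to k}t^{-1}\otimes V_j\otimes V_k .$$
We write its elements as $(B_j,I_j,\psi)$. We omit the index $j$ when it is clear, and then write $B=(B_1,B_2)$.

Let $\mu_j\in\mathfrak g_j^*$ be the pullback of the form along
$$\delta_j=(B_j,I_j^*):\ V_j\to\mathbf C^2\otimes V_j\oplus W_j .$$
Up to normalisation, $\mu=[B_1,B_2]+II^*$ is the ADHM moment map.

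**2.2.2.** For an edge $j\to k$, put
$$d\psi=\big((B_j\otimes1-1\otimes B_k)\psi,\ (I_j^*\otimes1)\psi,\ (1\otimes I_k^*)\psi\big).$$
This lies in the orthogonal space
$$E_{jk}=\mathbf C^2\otimes V_j\otimes V_k\ \oplus\ W_j\otimes V_k\ \oplus\ V_j\otimes W_k .$$

In $(d\psi,d\psi)$ the terms involving both $B_j$ and $B_k$ vanish. Indeed, they pair $\psi$ with its image under a self-adjoint operator, and the form on $V_j\otimes V_k$ is alternating. The remaining terms are linear in $\mu_j$ and $\mu_k$. Thus
$$\sum_{\text{edges}}(d\psi,d\psi)=-2\sum_j\langle\mu_j,\nu_j\rangle,$$
where $\nu_j\in\mathfrak g_j$ is, up to normalisation, a signed sum of the operators $\psi\psi^*$ for the two edges at $j$.

Hence $\sigma=(\mu,\nu,d\psi)$ is an invariant isotropic section of
$$E=\bigoplus_j\big(t^2\mathfrak g_j^*\oplus t^{-2}\mathfrak g_j\big)\oplus\bigoplus_{j\to k}E_{jk}.$$
We orient $E$ by
$$\Lambda=\bigoplus_jt^2\mathfrak g_j^*\ \oplus\ \bigoplus_{j\to k}\big(\mathbf C_{\varepsilon_-}\otimes V_j\otimes V_k\oplus W_j^+\otimes V_k\oplus V_j\otimes W_k^+\big).$$

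### 2.3. Fixed points

**2.3.1.** Let $\mathcal U=\sigma^{-1}(0)/\!/G$. For a rational hyperplane $H\subset\operatorname{Lie}T$, let $T_H$ be the corresponding subtorus.

**Lemma 2.3.2.** *Let $A\subset T$ be a subtorus on which $\varepsilon_1,\varepsilon_2$ are independent.*

1. *If $\operatorname{Lie}A$ lies in no Kac hyperplane, and each class of weights of each $W_j$ modulo $\mathbf Z\varepsilon_1+\mathbf Z\varepsilon_2$ has at most two members, then $\mathcal U^A=\{0\}$.*
2. *Let $A=T_H$ for a Kac hyperplane at the node $j$. If $d_j<2\ell(H)$, then $\mathcal U^A=\{0\}$. Otherwise $\mathcal U^A$ is a curve, parametrised by a $G$-invariant function $f:X\to\mathbf C_h$ of weight $h$.*

*Proof.* Represent a point of $\mathcal U^A$ by a closed orbit. By Luna's criterion [Lu], it is a semisimple framed module. So $V=V^0\oplus V'$, where $V^0$ is generated by the images of the $I_j$, and $V'$ is its orthogonal.

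Let $u$ be the sum of the maps $V_j\to V_{j+1}$ given by $\psi$. The equation $\sigma=0$ implies that $B_1,B_2,u,u^*$ commute up to sign on each $V_j$, and that $u,u^*$ kill the images of the $I_j$. Thus $\psi$ vanishes on $V^0$.

Each of the four operators is conjugate to all its nonzero multiples, so it is nilpotent. On a simple summand of $V'$, the kernel of each is a nonzero submodule. Hence all four vanish on $V'$.

It remains to classify the stable and costable ADHM data $V_j^0$ which are graded by $A$. They split according to the classes of weights of $W_j$. For any word $w$, the operator $I^*w(B)I$ shifts weights by $r\varepsilon_1+s\varepsilon_2$ with $r,s\ge1$. So a class with one member contributes nothing.

For a class with two members, these operators can only map one weight line to the other. By costability $I$ kills the second line, and by stability $I^*$ lands in it. Then $II^*=0$, so $B_1$ and $B_2$ commute. The summand is a graded quotient of $\mathbf C[B_1,B_2]$, and by costability it has one-dimensional socle. It is therefore
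$$R=\mathbf C[B_1,B_2]/(B_1^r,B_2^s),$$
and the two weights differ by $r\varepsilon_1+s\varepsilon_2$. The datum is determined by the one nonzero matrix entry $f$ of $I^*B_1^{r-1}B_2^{s-1}I$.

If the class is not self-dual, then $V_j^0=R\oplus R^*$ and $\alpha=\pm e_i\pm e_k$. If it is self-dual, then $V_j^0=R$ with its socle pairing. This pairing is symmetric, so the node is symplectic and $\alpha=\pm2e_i$. In both cases the datum exists, has dimension $2\ell(H)$, and has its form determined by the operators $I^*w(B)I$. Finally, a hyperplane makes at most one pair of weights congruent, up to sign. ∎

### 2.4. The partition function

**2.4.1.** Let $A\subset T$ be a subtorus with $\mathcal U^A=\{0\}$. Call a polarised smooth projective $G\times A$-variety $P$ *admissible* if every semistable point of $X\times P$ is stable.

In that case $M=(X\times P)^{ss}/G$ is a smooth Deligne–Mumford stack, proper over $X/\!/G$. The fixed zeros of $\sigma$ lie over $0$, so they are compact. Put
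$$I(P)=\int_Me(TP)\,e(E,\sigma).$$

**Proposition 2.4.2.** *The flag variety $\mathrm{Fl}$ of $G$ is admissible for a generic polarisation. Put $I_d=I(\mathrm{Fl})/\chi(\mathrm{Fl})$. Then $I(P)=\chi(P)\,I_d$ for every admissible $P$.*

*Proof.* Here $\mathrm{Fl}$ is the quotient of $G$ by a connected Borel subgroup. Polarise $Q=P\times\mathrm{Fl}$ by a positive multiple of the polarisation of $P$ and a regular dominant weight $\eta$.

The stabiliser of a polystable point of $X\times Q$ is reductive and lies in a Borel subgroup, so its identity component is a torus. The polarisation must have weight zero on this torus. This imposes as many independent linear conditions on $\eta$ as the dimension of the torus, and only finitely many such sets of conditions occur.

Hence a generic polarisation is admissible, and a generic path of polarisations meets only stabilisers of dimension at most one. Taking $P$ to be a point in this argument gives the first claim.

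When the polarisation of one factor dominates, the quotient is a bundle whose fibre is the other factor. Then $I(Q)$ equals $\chi(\mathrm{Fl})I(P)$ or $\chi(P)I(\mathrm{Fl})$. So it is enough to show that $I(Q)$ does not change across a wall.

Apply localisation to the master space of the wall [Th], and let $y$ be the additional equivariant parameter. The additional torus acts trivially on $\mathcal U$, so by 2.1.1(a) the total integral is polynomial in $y$. The jump of $I(Q)$ is therefore a sum of integrals of the coefficient of $y^{-1}$ in
$$\frac{e(\Lambda^{\rm mov})\,e(\mathfrak g^{\rm mov})}{e(X^{\rm mov})}. \tag{2}$$
Here the moving parts are taken for a cocharacter of $G$. The moving part of $TQ$ has cancelled against the insertion $e(TQ)$.

The weights in (2) come in pairs $c\pm\xi$, where $c$ is a weight of $T$ and $\xi$ is a weight of $G$. Such a pair contributes $-\xi^2(1+O(y^{-2}))$.

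In $\Lambda+\mathfrak g-X$ all nonzero $G$-weights cancel, except for the weights $x$ of the $V_j$ and their doubles. The multiplicities of $2x$ and $x$ are $2$ and $-2$ at an orthogonal node, and $-2$ and $2$ at a symplectic node. So (2) is a constant plus $O(y^{-2})$, and there is no jump. ∎

**Definition 2.4.3.** Put $\gamma_j=1/4$ at orthogonal nodes and $\gamma_j=(-1)^N4$ at symplectic nodes. The *instanton partition function* is
$$Z=\sum_d I_d\prod_j\gamma_j^{d_j}q_j^{d_j/2}.$$

**2.4.4. Remark.** Formal abelianisation writes $I_d$ as a contour integral of $e(\mathfrak g/\mathfrak t)\,e(\Lambda)/e(X)$ over a Cartan subalgebra $\mathfrak t\subset\mathfrak g$. Each node gives the Nekrasov–Shadchin integrand [NS]. Each edge gives
$$\frac{e(W_j^+\otimes V_k)\ e(V_j\otimes W_k^+)\ e(\mathbf C_{\varepsilon_-}\otimes V_j\otimes V_k)}{e(t^{-1}\otimes V_j\otimes V_k)},$$
which is the square root of the massless bifundamental factor, as in [HKS1, HKS2]. The proofs do not use this description.

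## 3. Poles of the partition function

In this section we show that $Z$ is a recursive system.

### 3.1. Symmetry, boundedness and Higgsing

**Proposition 3.1.1.** *$Z$ satisfies (S), (B), and (H) with $v=1$.*

*Proof.* (S). The isometry groups of the $W_j$ preserve $X$, $E$ and $\sigma$. A sign change at $j$ replaces a line of $W_j^+$ by its dual. This changes the orientation by $(-1)^{d_k}$ for each edge between $j$ and $k$. If $j$ is symplectic, then $d_k$ is even.

(B). Localise to the fixed locus of the subgroup $\mathbf C^*\subset T$ with parameter $\tau$. On each component the $V_j$ are graded, and $\tau$ enters only through the ratio (2). It is enough to show that this ratio has virtual rank zero. The total rank of $\Lambda+\mathfrak g-X$ is
$$\sum_jd_j\big(\pm2-\dim W_j+\dim W^+_{j-1}+\dim W^+_{j+1}\big)=0,$$
with the upper sign at orthogonal nodes.

The fixed part also has rank zero. The degree zero parts of the $V_j$ contribute the same sum for rank $N-1$. If the parts of $V_j$ of degrees $\pm1$ each have dimension $n$, they contribute $-2n$ through $W_j$ and $2n$ through $W^+_{j\pm1}$. All other contributions cancel.

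(H). With one gauge node there is no field $\psi$. Restrict to the subtorus in (H), to which Lemma 2.3.2(1) applies. The summand $K=t\otimes V\otimes(\mathbf C_\tau\oplus\mathbf C_{-\tau})$ of $X$ has $T$-weights $\varepsilon_+\pm\tau$. It is isomorphic to an isotropic subspace of $V\otimes(W_2\oplus W_0)\subset E$.

Add $\theta$ times the projection $X\to K$ to $\sigma$, for $0\le\theta\le1$. The zeros stay inside $\sigma^{-1}(0)$. At $\theta=1$, Lemma 2.1.2 gives the integral of one lower rank. The orientation changes by $(-1)^{\dim V}$, which is cancelled by the sign in $\gamma$. ∎

### 3.2. Residues

**Proposition 3.2.1.** *$Z$ satisfies (P). For $H$ at the node $j$, let $V^0$ be the fixed datum of Lemma 2.3.2. Let $N_1$ be the sum of the nonzero $T_H$-weight spaces in the tangent space to the moduli of framed bundles at $V^0$. Then*
$$c_H=\gamma_j^{2\ell(H)}\ \frac{e\big(V^0\otimes(W_{j-1}^+\oplus W_{j+1}^+)\big)}{e(N_1)}. \tag{3}$$

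*Proof.* By localisation, the poles of $I_d$ lie on rational hyperplanes. Those involving only $\varepsilon_1,\varepsilon_2$ are invisible over $\mathbf K$. By 2.1.1(a) and Lemma 2.3.2, the others are Kac hyperplanes with $d_j\ge2\ell(H)$. Fix one of these. By (S) we may take $\alpha=e_1-e_2$ or $\alpha=2e_1$.

*Step 1: the residue is supported at one orbit.* We obtain $hI_d$ by inserting the Euler class of $\mathbf C_h$, localised by $f$. The $T_H$-fixed support is then compact, so $hI_d$ is regular on $H$.

The function $f$ is $T_H$-invariant, so on $H$ we may deform it to $f-1$. The fixed support now lies over a single closed orbit. It is the orbit of $x_0=V^0\oplus0$ with $f(x_0)=1$.

We regard $\tilde\sigma=(\sigma,f-1,0)$ as an isotropic section of $E$ plus a trivial hyperbolic plane.

*Step 2: the slice.* Write $V_j=V^0\oplus V'$, and let $d'$ be $d$ with $d_j$ lowered by $2\ell(H)$. The stabiliser of $x_0$ in $G\times T_H$ is $G'\times T_H$, where $G'$ is the group for $d'$.

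Let $\mathcal N$ be an invariant complement to $\mathfrak g\cdot x_0$ in $X$. By Luna's slice theorem [Lu], we may compute the residue on $(\mathcal N\times\mathrm{Fl})^{ss}/G'$, near the fibre over $0$. The variety $\mathrm{Fl}$ is still the flag variety of $G$. Semistable points near that fibre are stable, and by scaling $\mathcal N$ they all are.

Put $M^0=\mathbf C^2\otimes V^0\oplus W_j$. The map $\delta:V^0\to M^0$ is injective with isotropic image. Put
$$W'=(\delta V^0)^\perp/\delta V^0 .$$
Its character is $W_j-(t+t^{-1}-\mathbf C^2)V^0$. For the rectangle $R$, this replaces two weights $c\mp\frac12(r\varepsilon_1+s\varepsilon_2)$ by $c\mp\frac12(r\varepsilon_1-s\varepsilon_2)$. So $W'$ has parameter $a'$.

Let $X',E',\sigma'$ be the data of section 2.2 for $d'$, with $W'$ in place of $W_j$.

The blocks of $B_j$ and $I_j^*$ going from $V'$ to $V^0$ and to $W_j$ together form a map $\beta:V'\to M^0$. The linearised moment map equation says that $\beta$ lands in $(\delta V^0)^\perp$. The action of $\mathfrak g$ changes $\beta$ by maps into $\delta V^0$. For each neighbour $k$, the linearisation of $d\psi$ is $\delta\otimes1$ on $V^0\otimes V_k$, and is zero on $V'\otimes V_k$.

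After choosing a lift $W'\subset M^0$, we can therefore take
$$\mathcal N=X'\oplus N_1\oplus N_2 .$$
Here $d\tilde\sigma$ kills $X'\oplus N_1$, and maps $N_2$ isomorphically onto an isotropic subspace $K$. The space $N_1$ is the kernel of $df$ on the tangent space to the moduli of bundles. It has no zero weight, since $x_0$ is an isolated fixed point on $f=1$.

The space $K$ is the sum of the line containing $f-1$, the blocks of $t^2\mathfrak g_j^*$ involving $V^0$, and the spaces $\delta V^0\otimes V_k$. Hence
$$K^\perp/K=E'\ \oplus\ V^0\otimes(W_{j-1}\oplus W_{j+1}).$$
Substituting in the formulas of section 2.2 shows that, for $n'\in X'$, the vector $\sigma(n')$ lies in $K^\perp$ and has image $(\sigma'(n'),0)$. The map $\beta$ plays the role of $I_j^*$.

*Step 3: degeneration.* For $n'\in X'$ and $n''\in N_1\oplus N_2$, put
$$\sigma_\lambda(n',n'')=\lambda^{-2}\,\tilde\sigma(x_0+\lambda n'+\lambda^2n'').$$
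These are isotropic sections, and the family extends to $\lambda=0$. The section $\sigma_0$ has $E'$-component $\sigma'(n')$. Its $K$-component is $d\tilde\sigma(n'')$ plus a function of $n'$, and its other components vanish.

Take a small neighbourhood of $0$ in $\mathcal N/\!/G'$ which is preserved by the scalings with $0<\lambda\le1$. Over it, the fixed zeros of every $\sigma_\lambda$ lie over $0$. For $\lambda>0$ this follows from Step 1. For $\lambda=0$ it follows from Lemma 2.3.2(1), applied to $a'$.

So we may use $\sigma_0$. By Lemma 2.1.2 the integral reduces to one on $X'\oplus N_1$. By Proposition 2.4.2, applied to the $G'\times T_H$-variety $\mathrm{Fl}$,
$$\operatorname{Res}_HI_d=\pm\frac{e\big(V^0\otimes(W^+_{j-1}\oplus W^+_{j+1})\big)}{e(N_1)}\ I_{d'}(a').$$

*Step 4: the sign.* It compares the orientations of each $M^0\otimes V_k$ given by two maximal isotropic subspaces of $M^0$, namely
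$$\mathbf C_{\varepsilon_-}\otimes V^0\oplus W_j^+\qquad\text{and}\qquad\delta V^0\oplus W'^+ .$$
If $M^0$ is symplectic, its Lagrangian Grassmannian is connected, and the sign is $+$.

If $M^0$ is orthogonal, the ratio of the Euler classes of the two subspaces is $\pm1$, according to whether they give the same orientation. This ratio tends to $1$ as $a_1,a_2\to\infty$ along $H$. So the sign is again $+$. ∎

## 4. Twisted vertex operators

In this section we construct the twist field. The only representation theory needed is that of Virasoro Fock modules. We reduce to it one simple root at a time, as in [MO, BFN]. We allow $N=1$ throughout the section.

### 4.1. The Pfaffian current

**4.1.1.** Take currents $J_i(z)=\sum_nJ_{i,n}z^{-n}$ for $1\le i\le N$, with
$$[J_{i,m},J_{k,n}]=\kappa m\,\delta_{ik}\,\delta_{m+n,0}.$$
Let $\mathcal F(a)$ be the Fock module with vacuum $|a\rangle$ and $J_{i,0}=a_i$. For a parameter of orthogonal type all modes are integral. For a parameter of symplectic type, $J_N$ has modes in $\frac12+\mathbf Z$.

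Let $L_0$ be the level, and let $n_k$ be the dimension of the level $k$ part. With $D=z\partial_z$, the *Pfaffian current* is
$$\mathrm{Pf}(z)=(J_1+\hbar D)\cdots(J_{N-1}+\hbar D)\,J_N(z).$$
Transposition $J_{i,n}\mapsto J_{i,-n}$ sends $\mathrm{Pf}(z)$ to $\mathrm{Pf}(1/z)$ with $\varepsilon=(\varepsilon_1,\varepsilon_2)$ replaced by $-\varepsilon$.

**4.1.2.** By Wick's theorem and locality, we may define currents $U^k$ by
$$(e^{u/2}-e^{-u/2})^{2N}\,\mathrm{Pf}(ze^{u/2})\,\mathrm{Pf}(ze^{-u/2})=\sum_{k\ge0}U^k(z)\,u^{2k}.$$

A term of the Wick expansion with $m$ uncontracted currents has a pole of order at most $2N-m$. So $U^k$ has degree at most $2k$ in the $J_i$. It also has degree at most two in each single $J_i$.

The part of $U^k$ of degree $2k$ contains no derivatives, is even in $J_N$, and is the same for both types of module. At $\hbar=0$ it is $\kappa^{N-k}e_k(J_1^2,\dots,J_N^2)$, where $e_k$ is the elementary symmetric polynomial.

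We call $U^1,\dots,U^{N-1},\mathrm{Pf}$ the *generators*.

### 4.2. Reduction to the Virasoro algebra

**4.2.1.** Let $K(z)$ be a current with $[K_m,K_{-m}]=2\kappa m$, and let $F(p)$ be its Fock module with $K_0=p$. Up to normalisation,
$$\mathsf T(z)={:}K^2{:}+2\hbar DK$$
is a Virasoro current of central charge $1+6\hbar^2/\varepsilon_1\varepsilon_2$. We use the following facts [FF, TK].

- (V1) Let $\varepsilon_1/\varepsilon_2$ be generic, and $p\ne\pm(r\varepsilon_1+s\varepsilon_2)$ for all $r,s\ge1$. Then there is a Virasoro isomorphism $F(p)\cong F(-p)$ preserving the vacuum.
- (V2) For generic $\varepsilon_1/\varepsilon_2$, there is a Virasoro surjection $F(-r\varepsilon_1-s\varepsilon_2)\to F(-r\varepsilon_1+s\varepsilon_2)$ which lowers the level by $rs$.
- (V3) Let $\beta=-\varepsilon_1/\varepsilon_2$ be a positive integer. Then the constant term in $t_1,\dots,t_r$ of
$$\prod_{k\ne l}\Big(1-\frac{t_k}{t_l}\Big)^{\beta}\prod_kt_k^{-s}\ \exp\Big(-\sum_{n>0,\,k}\frac{K_{-n}t_k^n}{n\varepsilon_2}\Big)\exp\Big(\sum_{n>0,\,k}\frac{K_nt_k^{-n}}{n\varepsilon_2}\Big)$$
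is a Virasoro map $F(s\varepsilon_2-r\varepsilon_1)\to F(s\varepsilon_2+r\varepsilon_1)$.

To each simple root $\alpha$ we attach such a current, with $K_0=\alpha(a)$. For $\alpha=e_i\mp e_{i+1}$, take $K=J_i\mp J_{i+1}$. Expanding the two relevant factors shows that $\mathrm{Pf}$ depends only on $\mathsf T$ and on currents commuting with $K$.

For $\alpha=2e_{N-1}$, take $K(w)=2J_{N-1}(w^2)+2J_N(w^2)$. Then $8(J_{N-1}+\hbar D)J_N$ is the odd part of $\mathsf T(w)$, so the same conclusion holds.

Thus the maps in (V1)–(V3) commute with $\mathrm{Pf}$. In particular we get *reflections* $\mathcal F(a)\cong\mathcal F(s_\alpha a)$. For $a\in H(\alpha,r,s)$ we get surjections $S:\mathcal F(a)\to\mathcal F(a')$ which lower the level by $\ell(H)$.

**Lemma 4.2.2.** *Apply the ordered monomials of level $k$ in the negative modes of the generators to $|a\rangle$. Up to a factor in $\mathbf K^\times$, their determinant in the oscillator basis is*
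$$\prod_{\alpha>0}\ \prod_{r,s\ge1}\big(\alpha(a)+r\varepsilon_1+s\varepsilon_2\big)^{n_{k-\ell(H(\alpha,r,s))}}.$$

*Proof.* Let $a$ be a generic point of $H(\alpha,r,s)$ with $\alpha>0$. By reflections in other simple roots we may assume that $\alpha$ is simple. The map $S$ kills the vacuum, and so kills all the monomials. Hence the product divides the determinant.

Consider a monomial whose generators have total degree $m$ in the $J_i$. Its coefficient at a product of $m'$ oscillators has degree at most $m-m'$ in $a$. The part of exactly this degree comes from the top-degree terms of the generators, with annihilation operators dropped.

The matrix of these parts is block triangular. Its diagonal blocks are tensor products of symmetric powers of the Jacobian of the top-degree terms. In the symplectic type we take the Jacobian at $J_N=0$, where it splits into a block for the $U^k$ and a block for $\mathrm{Pf}$. By 4.1.2 it is generically invertible at $\hbar=0$, and hence over $\mathbf K$.

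So the determinant is nonzero. Its degree is the sum of $\deg-1$ over all occurrences of generators in the monomials.

A generator with integral modes occurs $A=\sum_{r,s}n_{k-rs}$ times in total. One with half-integral modes occurs $A'=\sum_{r\text{ odd},\,s}n_{k-rs/2}$ times. In the orthogonal type the degree is $N(N-1)A$. In the symplectic type it is
$$(N-1)^2A+(N-1)A'=(N-1)(N-2)A+(N-1)(A+A').$$
Since $A+A'=\sum_{r,s}n_{k-rs/2}$, in both cases this is the degree of the product. ∎

### 4.3. Twist fields

**Definition 4.3.1.** Let $a,b$ be parameters of opposite types. A *twist operator* is a linear map $\Phi$ from $\mathcal F(a)$ to the completion of $\mathcal F(b)$ such that
$$(1+z)^{1/2}\ \Phi\ \mathrm{Pf}(z)=z^{1/2}(1+z^{-1})^{1/2}\ \mathrm{Pf}(z)\ \Phi . \tag{4}$$
The square roots are expanded at $0$ on the left and at $\infty$ on the right. We call $\Phi$ *normalised* if $\langle b|\Phi|a\rangle=1$.

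Equation (4) says that $(1+z)^{1/2}\mathrm{Pf}(z)$ is regular at the insertion point $z=-1$. This is the condition for a simple puncture in [Ta].

**4.3.2. Ward recursion.** Apply (4) twice and use 4.1.2. We obtain the same relation for $\sum U^ku^{2k}$, with prefactor
$$\big((1+ze^{u/2})(1+ze^{-u/2})\big)^{1/2}.$$
This prefactor is $1+O(z)$ at $0$, and $O(z)$ at $\infty$.

Let $\mathsf X$ be $\mathrm{Pf}$ or some $U^k$, and take the coefficient of $z^n$ with $n>0$. We find that $\langle v|\Phi\,\mathsf X_{-n}|w\rangle$ is a $\mathbf Q$-linear combination of terms
$$\langle v|\Phi\,\mathsf X'_m|w\rangle\quad(m>-n),\qquad\qquad\langle v|\mathsf X'_m\,\Phi|w\rangle\quad(m\le0), \tag{5}$$
where $\mathsf X'$ is $\mathrm{Pf}$ or one of $U^0,\dots,U^k$. All these terms have smaller total level.

The transpose of a twist operator is a twist operator for $-\varepsilon$, so there is also a transposed recursion. By Lemma 4.2.2, a twist operator is therefore determined by $\langle b|\Phi|a\rangle$, provided that for all $\alpha>0$ and $r,s\ge1$,
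$$a\notin H(\alpha,r,s),\qquad b\notin H(-\alpha,r,s). \tag{6}$$

**Theorem 4.3.3.** *Over $\mathbf K(a,b)$ there is a unique normalised twist operator $\Phi(b,a)$.*

*Proof.* Uniqueness was just shown. For existence, by transposition we may take $a$ of orthogonal type.

*Special solutions.* For $N=1$, take the twist field $\Theta$ of a free boson. Its matrix elements are given by Wick's theorem, from the one-point function and propagator
$$\frac{a}{\sqrt{1+z}},\qquad\qquad\frac{\kappa zw}{(z-w)^2}\cdot\frac{2+z+w}{2\sqrt{(1+z)(1+w)}} .$$

Let $\Gamma$ be the normalised exponential vertex operator of one boson, with $J_n\Gamma-\Gamma J_n=(-1)^n\varepsilon_+\Gamma$. Let $\mathrm{Pf}^\flat$ be the Pfaffian current of $J_2,\dots,J_N$. Then
$$(1+z)^{1/2}\,\mathrm{Pf}=\Big(J_1+\hbar D-\frac{\varepsilon_+z}{1+z}\Big)(1+z)^{1/2}\,\mathrm{Pf}^\flat ,$$
and $\Gamma$ intertwines the two expansions of the first factor on the right. So for any twist operator $\Phi^\flat$ of rank $N-1$,
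$$\Gamma\otimes\Phi^\flat\ \text{ is a twist operator with }\ b_1=a_1+\varepsilon_+. \tag{7}$$
In particular, $\Phi_0=\Gamma^{\otimes(N-1)}\otimes\Theta$ is a twist operator.

*A dense set of solutions.* Let $\beta$ be a positive integer. Choose integers $1\le r_1\le\dots\le r_{N-1}$ and $s_i\ge1$, and put $r_0=0$. Let $S_i$ be the map (V3) for the root $e_i-e_{i+1}$ and the labels $r_i,s_i$. Then $\Phi_0S_{N-1}\cdots S_1$ is a twist operator when
$$a_i-a_{i+1}=s_i\varepsilon_2-(r_i-r_{i-1})\varepsilon_1,\qquad b_i=a_i+(r_i-r_{i-1})\varepsilon_1+\varepsilon_+ .$$
The coordinate $a_N$ is free. We claim that the vacuum element is a nonzero polynomial in $a_N$.

Put $n=\sum r_is_i$. By Wick's theorem for $\Theta$, the coefficient of $a_N^n$ is $(-\frac12)^n$ times the coefficient of $J_{N,-1}^n$ in $S_{N-1}\cdots S_1|a\rangle$. We compute the latter as in [AMOS], using Jack polynomials $P_\lambda$ with parameter $1/\beta$ [Ma, VI.10].

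Consecutive groups of variables are coupled by the Cauchy kernel $\prod(1-t^{(i)}/t^{(i+1)})^{-\beta}$. By orthogonality, taking the constant term in $t^{(i)}$ turns $P_\lambda(1/t^{(i)})$ into a nonzero multiple of $P_\lambda(1/t^{(i+1)})$. The factor $\prod t^{-s_{i+1}}$ then adds a rectangle to $\lambda$. The last constant term is a nonzero multiple of the coefficient of $P_\lambda$ in $p_1^n$, which is positive. This proves the claim.

The points $(\varepsilon,a,b)$ obtained in this way, with nonzero vacuum element, are Zariski dense.

*Conclusion.* Equation (4) is a system of linear equations over $\mathbf Q[\varepsilon,a,b]$, each involving finitely many matrix elements. Suppose it has no normalised solution over the fraction field. Then a nonzero polynomial multiple of $\langle b|\Phi|a\rangle$ is a finite combination of the equations. That polynomial vanishes on our dense set, which is a contradiction. ∎

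## 5. Conformal blocks

In this section we show that conformal blocks also form a recursive system.

### 5.1. Sphere and torus blocks

**Definition 5.1.1.** Write $\Phi_j=\Phi(a^{(j+1)},a^{(j)})$. The *conformal block* of a linear or cyclic quiver is, respectively,
$$\mathcal B=\langle a^{(L+1)}|\,\Phi_L\,q_L^{L_0}\cdots\Phi_1\,q_1^{L_0}\,\Phi(a^{(1)},a^{(0)})\,|a^{(0)}\rangle,\qquad\mathcal B=\operatorname{Tr}\big(\Phi_L\,q_L^{L_0}\cdots\Phi_1\,q_1^{L_0}\big).$$

**Proposition 5.1.2.** *$\mathcal B$ is a recursive system.*

*Proof.* (S). By uniqueness, the reflections intertwine the normalised twist operators. So does the automorphism $J_N\mapsto-J_N$, which negates $\mathrm{Pf}$. This automorphism changes the sign of $a_N$ in the orthogonal type, and acts as $(-1)^{2L_0}$ in the symplectic type.

(P). Run the recursion (5) over the local ring of a point satisfying (6). It shows that $\Phi(b,a)$ is regular there. With $\langle v|=\langle b|$, it shows that $\langle b|\Phi(b,a)$ is polynomial in $b$. Together with the transposed statement, this shows that the poles of $\mathcal B$ lie on Kac hyperplanes at gauge nodes.

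By (S), it remains to treat $H=H(\alpha,r,s)$ with $\alpha$ simple. Let $a$ be the parameter of the node, and let $b,b'$ be those of the next and previous nodes. The operator $\Phi(a,b')$ is regular on $H$.

Over the local ring of $H$, let $\mathcal M$ be the kernel of
$$\mathcal F(a)\to\mathcal F(a)|_H\xrightarrow{\ S\ }\mathcal F(a').$$
It is stable under all modes, and it contains $h\mathcal F(a)$ and the monomials of Lemma 4.2.2. By that lemma, the span of the monomials has the same colength as $\mathcal M$ in each level. So they span $\mathcal M$, and (5) shows that $\Phi(b,a)$ is regular on $\mathcal M$.

Thus $\Phi(b,a)$ has at most a simple pole on $H$, and its residue factors through $S$. By uniqueness there are scalars $\lambda,\lambda'$ with
$$\operatorname{Res}_H\Phi(b,a)=\lambda\,\Phi(b,a')\,S,\qquad S\,\Phi(a,b')=\lambda'\,\Phi(a',b').$$
These scalars are polynomial in $b$ and $b'$ respectively, so we may also set $b=b'$, as is needed for the cyclic quiver with $L=2$. Since $Sq^{L_0}=q^{\ell(H)}q^{L_0}S$, we get (P) with $c_H=\lambda\lambda'$.

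(B). Add $\tau$ to $a_1$ and $b_1$, and work over the local ring of $\tau=\infty$. Let $c\ne0$ be the coefficient of $J_1^2$ in $U^1$. The currents
$$\tau^{-1}\mathrm{Pf},\qquad\tau^{-2}U^k,\qquad\tau^{-1}(U^1-c\tau^2)$$
are regular, and they satisfy (5) with regular coefficients. For the third current, note that $(1+z)c\tau^2$ cancels from the two sides of the relation, and that $U^0$ is a constant.

The limits of the first two families span the same space as $\mathrm{Pf}^\flat$ and the currents $U^k$ of rank $N-1$. The limit of the third is $2cJ_1$ plus terms not involving $J_1$.

By Lemma 4.2.2 in rank $N-1$, the images of the negative modes of these limits span all positive levels. By Nakayama's lemma the same holds over the local ring, and likewise for the transposes. The recursion now shows that every matrix element of $\Phi$ in the oscillator bases is bounded.

(H). By (7) and uniqueness, both twist operators factorise on the locus in (H). This gives (H), with $v$ the vacuum element of $\Gamma q^{L_0}\Gamma$. ∎

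## 6. Example: the first residues

In this section we compute $c_H$ for $r=s=1$ on both sides, which finishes the proof. We take one gauge node with parameter $a$ and masses $b,b'$. We write $\pi_b(x)=\prod_i(x^2-b_i^2)$.

### 6.1. Levels one half and one

**6.1.1. Long roots.** Let the node be symplectic. We have
$$\mathrm{Pf}_{-1/2}|a\rangle=\prod_i(a_i+\varepsilon_+)\,J_{N,-1/2}|a\rangle,$$
and (4) gives $\langle b|\Phi\,\mathrm{Pf}_{-1/2}|a\rangle=\prod b_i$. Using also the transposed identities, the coefficient of $q^{1/2}$ in $\mathcal B$ is
$$\frac{2\prod b_i\prod b_i'}{\kappa\prod(a_i^2-\varepsilon_+^2)}.$$
For $Z$ the group is $\mathrm O(1)$, and the coefficient is
$$(-1)^N4\cdot\frac12\cdot\frac{\prod b_i\prod b_i'}{\varepsilon_1\varepsilon_2\prod(\varepsilon_+^2-a_i^2)}.$$
These are equal, since $a$ has $N-1$ coordinates.

**6.1.2. Short roots.** For an orthogonal or symplectic node respectively, put
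$$g(x)=-\frac{x+\varepsilon_+}{2},\qquad\qquad g(x)=\frac{-2}{x(2x+\varepsilon_1)(2x+\varepsilon_2)}.$$
Let $\bar g$ be $g$ with $\varepsilon$ replaced by $-\varepsilon$. Put $\varphi_i(a)=\langle b|\Phi J_{i,-1}|a\rangle-\varepsilon_+$.

**Lemma 6.1.3.** *With $x=a_1+\varepsilon_+$, we have*
$$\varphi_1(a)=\frac{g(x)\,\pi_b(x)}{\prod_{i>1}\big((a_1+\hbar)^2-a_i^2\big)}.$$

*Proof.* By (5), $\varphi_1$ has degree at most two in each $b_i$. It is symmetric and even in the $b_i$. By (7) it vanishes at $b_1=x$. So it is $\pi_b(x)$ times a function of $a$, which we find by induction on $N$.

For the orthogonal type with $N=1$, equation (4) gives $\langle b|\Phi J_{-1}|a\rangle=-a/2$, as required.

For the symplectic type with $N=2$, let $\phi$ and $\phi'$ be the coefficients of $b_1^2b_2^2$ in $\langle b|\Phi J_{1,-1}|a\rangle$ and $\langle b|\Phi J_{2,-1/2}^2|a\rangle$. Wick's theorem gives
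$$U^1=\kappa\big({:}J_1^2{:}+{:}J_2^2{:}+2\hbar DJ_1\big)+\text{const}.$$
Apply (5) to $U^1_{-1}|a\rangle$ and to $\mathrm{Pf}_{-1/2}J_{2,-1/2}|a\rangle$. We get
$$2(x+\varepsilon_+)\phi+\phi'=0,\qquad\qquad\tfrac\kappa2\phi+x\phi'=\tfrac1x .$$
Hence $\phi=g(x)$.

For the inductive step, let $\tilde a$ be $a$ with $a_1,a_2$ exchanged. On level one, the reflection fixes $J_{1,-1}+J_{2,-1}$ and intertwines $\mathsf T_{-1}$. So $\varphi_1+\varphi_2$ and $(a_1-a_2+\hbar)(\varphi_1-\varphi_2)$ are symmetric in $a_1,a_2$. This gives
$$\varphi_1(a)-\varphi_2(a)=\frac{a_1-a_2-\hbar}{a_1-a_2}\big(\varphi_1(a)-\varphi_1(\tilde a)\big). \tag{8}$$

Put $b_1=a_1+\varepsilon_+$. By (7), $\varphi_1(a)=0$, and $\varphi_2(a)$ is the function $\varphi_1$ of rank $N-1$. The first factor of $\pi_b(a_2+\varepsilon_+)$ is $(a_2-a_1)(a_2+a_1+\hbar)$. So (8) gives the formula for $\varphi_1(\tilde a)$. ∎

**Proposition 6.1.4.** *For $H=H(e_1-e_2,1,1)$, write $a_1=x-\varepsilon_+$ and $a_2=x+\varepsilon_+$. For both $Z$ and $\mathcal B$,*
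$$c_H=\frac{g(x)\,\bar g(x)\ \pi_b(x)\,\pi_{b'}(x)}{4\hbar\,\varepsilon_1\varepsilon_2\,a_1a_2\,\Pi},\qquad\Pi=\prod_{i>2}(a_1^2-a_i^2)(a_2^2-a_i^2).$$

*Proof.* Let $\varphi_i'$ be the transposed matrix elements, obtained by $b\mapsto b'$ and $\varepsilon\mapsto-\varepsilon$. The residue of $\Phi(b,a)$ factors through $S$. So in the coefficient of $q$ in $\mathcal B$, only the term
$$\frac1{2\kappa}(\varphi_1-\varphi_2)(\varphi_1'-\varphi_2')$$
has a pole on $H$. By Lemma 6.1.3 and (8),
$$\operatorname{Res}_H(\varphi_1-\varphi_2)=\frac{g(x)\,\pi_b(x)}{a_2\prod_{i>2}(a_2^2-a_i^2)},\qquad(\varphi_1'-\varphi_2')|_H=\frac{-\bar g(x)\,\pi_{b'}(x)}{2\hbar a_1\prod_{i>2}(a_1^2-a_i^2)}.$$
This gives the formula for $\mathcal B$.

For $Z$ we use (3). The space $V^0$ has weights $\pm x$, so the numerator is $\pi_b(x)\pi_{b'}(x)$. The space $N_1$ consists of the nonzero weights of
$$t\otimes(\mathbf C^2\otimes\mathfrak p\oplus V^0\otimes W)-\mathfrak g-t^2\mathfrak g ,$$
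where $\mathfrak p$ and $\mathfrak g$ are formed from $V^0$. The nonzero weights of $t\otimes V^0\otimes W$ have product $16\hbar^2x^2a_1a_2\Pi$.

The remaining weights, together with $\gamma^2$, contribute to $c_H$ the factor
$$\frac{\hbar\,x^2a_1a_2}{\varepsilon_1\varepsilon_2}\qquad\text{or}\qquad\frac{16\hbar}{\varepsilon_1\varepsilon_2(4x^2-\varepsilon_1^2)(4x^2-\varepsilon_2^2)},$$
for an orthogonal or symplectic node respectively. In both cases this is $4\hbar x^2g\bar g/\varepsilon_1\varepsilon_2$, which gives the formula for $Z$. ∎

### 6.2. The correspondence

**Theorem 6.2.1.** *For every linear or cyclic quiver and every $N\ge2$,*
$$Z=C\cdot\mathcal B,\qquad C\in\mathbf Q(\varepsilon_1,\varepsilon_2)[[q_1^{1/2},\dots,q_L^{1/2}]].$$

*Proof.* Both series are recursive systems, by Propositions 3.1.1, 3.2.1 and 5.1.2. Their constants $c_H$ agree for $r=s=1$, by 6.1.1, Proposition 6.1.4 and (S). Apply Theorem 1.2.2. ∎

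**6.2.2. Example.** The definitions also make sense for $N=1$, where one can see the field $\psi$ at work by hand. Take three gauge nodes, with the middle one orthogonal, and take $d=(1,2,1)$. The coefficient of $q_1^{1/2}q_2q_3^{1/2}$ in $Z$ is
$$\frac{4a^2bb'}{\kappa^2}\cdot\frac{\hbar}{2\varepsilon_1\varepsilon_2}\sum\operatorname{Res}\frac{x^2(x^2-\varepsilon_-^2)^2\,dx}{(x^2-\varepsilon_+^2)\,\pi_a(x+\varepsilon_+)\,\pi_a(x-\varepsilon_+)}=\frac{bb'\big((a^2-\kappa)^2+2\varepsilon_+^2a^2\big)}{\kappa^3}.$$
The sum is over $x=\pm a-\varepsilon_+$ and $x=\varepsilon_+$. The last pole comes from $\psi$, and it cancels the singularities of the other two residues at $a=\pm\hbar$.

The same coefficient of $\mathcal B$ is $bb'(a^2-\kappa)^2/\kappa^3$, and its coefficient of $q_1^{1/2}q_3^{1/2}$ is $4a^2bb'/\kappa^2$. The difference is accounted for by the term $\varepsilon_+^2q_2/2\kappa$ of $C$, which one finds independently from $d=(0,2,0)$.
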